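\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{zdo}{Zariski Dense Orbit Conjecture}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sG}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Zariski dense orbits for conservative maps]{The Zariski Dense Orbit Conjecture for conservative maps with a non-degenerate periodic point}
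\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a variety of any dimension over an algebraically closed field of characteristic $0$, and let $f$ be a birational self-map of $X$ which preserves a volume form. We prove that the Zariski Dense Orbit Conjecture holds for $f$ as soon as $f$ has one non-degenerate periodic point. Non-degeneracy is a Zariski open and dense condition on a finite jet, and it allows the multipliers to be multiplicatively dependent. We obtain the same conclusion for exact symplectic birational self-maps of fourfolds over $\bar{\Q}$ whose first dynamical degree is greater than $1$. Both results come from a $p$-adic version of the Kolmogorov-Arnold-Moser theorem, in which the invariant tori fill an open set and therefore pass through algebraic points. As an application, in each dimension we prove the conjecture for a Zariski open set of volume-preserving rational recurrences.
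\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}

We fix an algebraically closed field $k$ of characteristic $0$. Varieties are irreducible. Let $f$ be a birational self-map of a variety $X$ of dimension $d\ge 2$. If no forward iterate of a point $x$ is an indeterminacy point of $f$, we write $\OO_f(x)=\{f^n(x)\colon n\ge 0\}$; whenever we use this notation, it is understood that the orbit is well-defined. We write $d_1(f)$ for the first dynamical degree of $f$. For $m\in\Z^r$, we let $|m|=\sum_i|m_i|$ and $|m|_p=\max_i|m_i|_p$.

A \emph{conservative periodic point} of $f$ consists of the following data: a point $o\in X(k)$ whose orbit is a cycle of smooth points at which $f$ is a local isomorphism, an iterate $g$ of $f$ which fixes $o$, and a rational differential form $\Omega$ with $g^*\Omega=\Omega$ which, near $o$, is either a volume form (type (V)) or a symplectic form (type (S)). There are formal coordinates $z_1,\dots,z_d$ centered at $o$ in which $\Omega$ is given by one of the formulas below; we call them \emph{standard}. In each case we also define an integer $r$, a tuple $I=(I_1,\dots,I_{d-r})$ of monomials, and a form $\beta$ such that $d\beta=\pm\Omega$:
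\begin{itemize}
\item[(V)] $\Omega=dz_1\wedge\dots\wedge dz_d$, \ $r=d-1$, \ $I_1=z_1\cdots z_d$, \ $\beta=z_d\,dz_1\wedge\dots\wedge dz_r$;
\item[(S)] $\Omega=\sum_{i=1}^r dz_{r+i}\wedge dz_i$, \ $d=2r$, \ $I_j=z_jz_{r+j}$, \ $\beta=\sum_{i=1}^r z_{r+i}\,dz_i$.
\end{itemize}
The torus $T=\G_m^r$ acts diagonally: $\lambda\in T$ multiplies $z_i$ by $\lambda_i$ for $i\le r$, and it fixes each $I_j$.

\begin{defi}\label{def:nondeg}
A conservative periodic point is \emph{non-degenerate} if there exist an integer $s\ge1$, standard coordinates $z$, an element $\lambda\in T(k)$, and polynomials $a_1,\dots,a_r\in k[I]$ without constant term and of degree at most $3s$ in $z$, such that:
\begin{itemize}
\item[(i)] $\lambda^m\ne1$ for each $m\in\Z^r$ with $0<\max_i|m_i|\le 3s+2$;
\item[(ii)] $g(z)=\lambda\exp(a(I))\cdot z+O(z^{3s+2})$, where $a=(a_1,\dots,a_r)$; and
\item[(iii)] $a_1,\dots,a_r$ are linearly independent modulo terms of degree greater than $s$ in $z$.
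\end{itemize}
\end{defi}

Condition (ii) is the Birkhoff normal form, and it can always be achieved when the multipliers satisfy (i). Condition (iii) is a twist condition of the kind used by R\"ussmann \cite{Ru}. Together they form a Zariski open and dense condition on a finite jet of $g$ (see Lemma~\ref{lem:open}).

\subsection{The Zariski Dense Orbit Conjecture}

The following conjecture goes back to Zhang \cite{Zh}, Amerik-Campana \cite{AC} and Medvedev-Scanlon \cite{MS}.

\begin{zdo}
Let $f$ be a dominant rational self-map of a variety $X$ over $k$. If there is no nonconstant $\varphi\in k(X)$ with $\varphi\circ f=\varphi$, then there exists $x\in X(k)$ such that $\OO_f(x)$ is Zariski dense in $X$.
\end{zdo}

This is a theorem when $k$ is uncountable \cite{AC}. Over $\bar{\Q}$, the difficulty is that countably many invariant subvarieties could contain all the points. Amerik \cite{Am} showed that a map of infinite order has an infinite orbit over $\bar\Q$. The conjecture is known, for instance, for birational maps of surfaces \cite{Xie15} and for endomorphisms of abelian varieties \cite{GS} and of smooth projective surfaces \cite{Xie25}. Matsuzawa and Xie \cite{MX} proved it for birational maps over $\bar\Q$ whose first dynamical degree exceeds the third one. For Calabi-Yau manifolds, see also \cite{Og}.

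The result closest to ours is the local criterion of Amerik, Bogomolov and Rovinsky \cite{ABR}: a dense orbit exists if $f$ has a fixed point whose multipliers are multiplicatively independent. Their proof linearizes $f$ on a $p$-adic neighborhood of that point, using the theorem of Herman and Yoccoz \cite{HY}. This criterion never applies at a conservative periodic point, since the product of the multipliers equals $1$. Moreover, a conservative germ is in general not even formally linearizable.

\subsection{Our results}

We obtain a local criterion for conservative maps. For volume forms it holds in every dimension (the proof is in Section~\ref{sec:volume}).

\begin{thm}\label{thm:volume}
Let $f$ be a birational self-map of a variety $X$ over $k$. If $f$ has a non-degenerate periodic point of type {\rm (V)}, then the Zariski Dense Orbit Conjecture holds for $f$.
\end{thm}

For symplectic forms we have the following result in dimension four (see Section~\ref{sec:symplectic}).

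\begin{thm}\label{thm:symplectic}
Let $f$ be a birational self-map of a fourfold $X$ over $\bar{\Q}$ with $d_1(f)>1$. Let $\eta$ be a rational $1$-form on $X$ such that $f^*\eta-\eta$ is the differential of a rational function. Assume that $f$ has a non-degenerate periodic point of type {\rm (S)} for $\Omega=d\eta$, at which $\eta$ is regular. Then the Zariski Dense Orbit Conjecture holds for $f$.
\end{thm}

For example, such a form $\eta$ exists for each symplectic polynomial automorphism of $\A^4$. Both theorems rely on the next statement, which we prove in Section~\ref{sec:tori}.

\begin{thm}\label{thm:tori}
Let $f$ be a birational self-map of a variety $X$ over $k$, with a non-degenerate periodic point of either type. Then there exist a finitely generated field of definition $K\subset k$, a prime $p$, an embedding $\bar K\hookrightarrow\C_p$, an iterate $g$ of $f$, and a nonempty $p$-adic open set $U\subset X(\C_p)$ with the following property. For each $x\in U$, the $f$-orbit of $x$ is well-defined, and the Zariski closure of $\OO_g(x)$ is irreducible of dimension at least $r$.
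\end{thm}

We show that $U$ is a union of invariant analytic tori of dimension $r$. Over the reals, invariant tori are provided by the Kolmogorov-Arnold-Moser theory; see \cite{Mo}, and \cite{CS,Xia} for volume-preserving maps. Our iteration follows Moser's proof of the twist theorem \cite{Mo}. The real tori form a nowhere dense set in general, and there is no reason for one of them to contain an algebraic point. Over $\C_p$, one can instead ask that the frequencies be linearly independent over $\Q_p$. This condition controls all the small divisors, and it is \emph{open}, because $\Z_p^r$ is compact. Maulik and Poonen \cite{MP} used the same compactness to avoid a countable union of subvarieties in a different problem. The idea of confining an orbit to an invariant $p$-adic domain comes from \cite{BGT,ABR}.

We do not prove the conjecture for all conservative maps: we need a non-degenerate periodic point, and for symplectic maps in dimension at least $6$ we obtain only the lower bound of Theorem~\ref{thm:tori} (see Remark~\ref{rem:limits}).

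\subsection{Further applications}

Multiplicative independence fails on a countable union of hypersurfaces in a space of parameters. In contrast, our hypothesis is algebraic. We let $G_N$ be the group of $N$-jets of formal automorphisms of $(\A^d,0)$ which preserve the standard form $\Omega$.

\begin{lemma}\label{lem:open}
Let $s\ge1$ and $N=3s+1$. If the multipliers of an element of $G_N$ satisfy {\rm (i)}, then it is conjugate to a jet of the form {\rm (ii)}. The elements of $G_N$ having a conjugate which satisfies {\rm (i)}, {\rm (ii)} and {\rm (iii)} form a Zariski open set. This set is dense if $s\ge d(d-1)$ in type {\rm (V)}, and if $s\ge2$ in type {\rm (S)}.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:open}]
The connected algebraic group $G_N$ is an extension of $\mathrm{SL}_d$ or $\mathrm{Sp}_{2r}$ by a unipotent group, and $T$ is a maximal torus. The weights $m$ of $T$ on $\Lie G_N$ satisfy $\max_i|m_i|\le N+1$. A vector field of weight $0$ has the form $\sum_i b_i(I)z_i\partial/\partial z_i$. If it preserves $\Omega$, then it kills $I$: in type (V) its divergence is the derivative of $I_1\sum_ib_i$ with respect to $I_1$, while in type (S) its Hamiltonian is a function of $I$. Hence the centralizer $C$ of $T$ consists of the jets of the form (ii).

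The semisimple part of an element of $G_N$ is conjugate to some $\lambda\in T$. The logarithm of the unipotent part is then fixed by $\Ad\lambda$, and so it lies in $\Lie C$ if (i) holds. This proves the first assertion. If $c\in C$ satisfies (i), then $\Ad c-1$ is invertible on $\Lie G_N/\Lie C$. Therefore the conjugation map $G_N\times C\to G_N$ is smooth, hence open, on the locus where (i) holds. Finally, (iii) is an open condition on $C$, and it can be satisfied when $k[I]$ contains $r$ nonconstant monomials of degree at most $s$ in $z$.
\end{proof}

Thus a single non-degenerate member of a family yields the conjecture for a Zariski open set of members. Here is an instance.

\begin{cor}\label{cor:recurrence}
Let $d\ge2$ and $D\ge d(d-1)+1$. In the space of pairs $(P,Q)$ of polynomials in $k[x_2,\dots,x_d]$ of degree at most $D$, there is a dense Zariski open set on which the Zariski Dense Orbit Conjecture holds for
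$$f(x_1,\dots,x_d)=\left(x_2,\dots,x_d,\ (-1)^{d+1}x_1+\frac{P(x_2,\dots,x_d)}{Q(x_2,\dots,x_d)}\right).$$
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:recurrence}]
These maps are birational and preserve $dx_1\wedge\dots\wedge dx_d$. The variety of fixed points is \'etale over the parameter space wherever no multiplier equals $1$. So, by Lemma~\ref{lem:open} and Theorem~\ref{thm:volume}, it suffices to find one pair $(P,Q)$ for which the origin is a non-degenerate fixed point, with $s=d(d-1)$.

We take $Q=1$ and $P(0)=0$. The linear part $L$ of $f$ is a companion matrix, and we choose it so that its eigenvalues are distinct and satisfy (i). Then $f=L\circ(\id+Rb)$, where $R$ is the nonlinear part of $P$ and $b$ is, up to sign, the first basis vector. Let $z$ be linear standard coordinates which diagonalize $L$. Since $b$ is a cyclic vector for $L$, all its $z$-coordinates $b_i$ are nonzero. A linear form $\ell=\sum_i\ell_iz_i$ does not involve $x_1$ exactly when $\sum_ib_i\ell_i=0$.

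Let $1\le j\le d-1$. Adding a multiple of $\ell^{dj+1}$ to $R$ leaves the lower terms of the normal form unchanged. In degree $dj+1$, it adds the same multiple of the $T$-invariant part of the vector field $\ell^{dj+1}b$, which is
$$\frac{(dj+1)!}{(j+1)\,j!^{\,d}}\,(\ell_1\cdots\ell_d)^j\, I_1^j\sum_{i=1}^d b_i\ell_i\,z_i\frac{\partial}{\partial z_i}.$$
As $\ell$ varies, these fields span $I_1^j\cdot\Lie T$. So we can prescribe, one after the other, the coefficients of $I_1,\dots,I_1^{d-1}$ in $a$, and thus achieve (iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:tori}}\label{sec:tori}

In Subsection~\ref{subsec:kam} we prove a conjugacy statement on a product of annuli and discs. In Subsection~\ref{subsec:chart} we apply it near the periodic point.

\subsection{Perturbations of a twist map}\label{subsec:kam}

Let $p$ be an odd prime, and let $|\cdot|$ be the absolute value of $\C_p$. We use variables $\theta=(\theta_1,\dots,\theta_r)$ and $y=(y_1,\dots,y_{d-r})$. For $\delta>0$, we let $\sA_\delta$ be the Banach algebra of all series
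$$G=\sum_{m\in\Z^r}G_m(y)\theta^m\quad\text{such that}\quad \|G_m\|e^{\delta|m|}\to0,$$
where each $G_m$ lies in the Tate algebra $\C_p\langle y\rangle$, endowed with the Gauss norm. The norm on $\sA_\delta$ is $\|G\|_\delta=\max_m\|G_m\|e^{\delta|m|}$, and for tuples we take the maximum of the norms. We write $[G]=G_0(y)$. The derivations $\partial_j=\theta_j\,\partial/\partial\theta_j$ do not increase the norm, and $[\partial_jG]=0$.

We let $\sG_\delta$ be the set of maps
$$\phi(\theta,y)=(\theta_1\exp u_1,\dots,\theta_r\exp u_r,\ y+w),$$
where $\xi=(u,w)\in\sA_\delta^d$ and $\|\xi\|_\delta\le|p|$. We abbreviate this as $\phi=\id+\xi$, and for $\phi'=\id+\xi'$ we put $\phi-\phi'=\xi-\xi'$. By the ultrametric inequality, each $G\in\sA_\delta$ satisfies
\begin{equation}\label{eq:lip}
\|G\circ\phi\|_\delta\le\|G\|_\delta\quad\text{and}\quad \|G\circ\phi-G\circ\phi'\|_\delta\le\|G\|_\delta\,\|\phi-\phi'\|_\delta.
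\end{equation}
Composition is given by $\phi\circ\phi'=\id+\xi'+\xi\circ\phi'$. The map $\xi'\mapsto-\xi\circ(\id+\xi')$ is a contraction, and so $\sG_\delta$ is a group. By \eqref{eq:lip}, the distance $\|\phi-\phi'\|_\delta$ is invariant under left and right composition.

To $\phi=\id+(u,w)\in\sG_1$ we attach $\Phi(\phi)\in\C_p\langle y\rangle^{d-r}$, which records the periods of $\beta$. Let $J$ be the sum of the identity matrix and the matrix $(\partial_ju_i)_{i,j}$. We put
$$\Phi(\phi)=\big[(y_1+w_1)\det J\big]\ \text{ in type (V)},\qquad \Phi(\phi)_j=\Big[\sum_{i}(y_i+w_i)J_{ij}\Big]\ \text{ in type (S)}.$$
We have
\begin{equation}\label{eq:flux1}
\Phi(\id)=y\quad\text{and}\quad\|\Phi(\phi)-\Phi(\phi')\|\le\|\phi-\phi'\|_1 .
\end{equation}
Also, if $\chi=\id+(\omega(y),b(y))\in\sG_1$, with $\omega$ and $b$ independent of $\theta$, then
\begin{equation}\label{eq:flux2}
\Phi(\phi\circ\chi)(y)=\Phi(\phi)(y+b(y)).
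\end{equation}
We say that $F\in\sG_2$ is \emph{exact} if $\Phi(F\circ\phi)=\Phi(\phi)$ for all $\phi\in\sG_1$.

For $\omega\in\C_p\langle y\rangle^r$ with $\|\omega\|\le|p|$, we let $R_\omega=\id+(\omega,0)$. For $0<\gamma\le|p|$, we say that $\omega$ is \emph{$\gamma$-independent} if
\begin{equation}\label{eq:dioph}
|m\cdot\omega(y)|\ge\gamma\,|m|_p\quad\text{for all $m\in\Z^r$ and all $y$ with $\max_j|y_j|\le1$.}
\end{equation}
The essential feature of \eqref{eq:dioph} is that it remains true, with the same $\gamma$, when $\omega$ is replaced by any $\omega'$ such that $\|\omega'-\omega\|<\gamma$.

\begin{pro}\label{pro:kam}
Let $F\in\sG_2$ be exact. Assume that $\|F-R_\omega\|_2\le2^{-10}\gamma^3$ for some $\gamma$-independent $\omega$. Then there exist $H\in\sG_1$ and a $\gamma$-independent $\omega_\infty$ such that $F\circ H=H\circ R_{\omega_\infty}$.
\end{pro}

\begin{proof}[Proof of Proposition~\ref{pro:kam}]
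We first solve the linearized equation.

\begin{lemma}\label{lem:cohom}
Let $\omega$ be $\gamma$-independent, let $0<\sigma<\delta$, and let $G\in\sA_\delta$. Then there exists $G^*\in\sA_{\delta-\sigma}$ such that
$$G^*\circ R_\omega-G^*=G-[G]\quad\text{and}\quad\|G^*\|_{\delta-\sigma}\le(\gamma\sigma)^{-1}\|G\|_\delta.$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cohom}]
For $m\ne0$, we have
$$|\exp(m\cdot\omega(y))-1|=|m\cdot\omega(y)|\ge\gamma|m|_p\ge\gamma/|m|$$
on the closed unit polydisc. So $\exp(m\cdot\omega)-1$ is a unit of $\C_p\langle y\rangle$, whose inverse has norm at most $|m|/\gamma$. We put $G_0^*=0$ and $G^*_m=G_m/(\exp(m\cdot\omega)-1)$, and we use the inequality $|m|e^{-\sigma|m|}\le1/\sigma$.
\end{proof}

We now fix the constants of the iteration:
$$\delta_n=1+2^{-n},\quad\sigma_n=2^{-n-2},\quad A_n=(\gamma\sigma_n)^{-1},\quad\epsilon_0=2^{-10}\gamma^3,\quad\epsilon_{n+1}=A_n^3\epsilon_n^2.$$
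Note that $\delta_{n+1}=\delta_n-2\sigma_n$. The numbers $\kappa_n=8A_n^3\epsilon_n$ satisfy $\kappa_0=1/2$ and $\kappa_{n+1}=\kappa_n^2$. Hence
\begin{equation}\label{eq:small}
\epsilon_n\le A_n\epsilon_n\le A_n^2\epsilon_n\le\kappa_n\gamma<\gamma\le|p|\quad\text{and}\quad\kappa_n\to0.
\end{equation}

We construct by induction maps $H_n\in\sG_{\delta_n}$ and $\gamma$-independent vectors $\omega_n$ such that $F_n=H_n^{-1}\circ F\circ H_n$ satisfies
\begin{equation}\label{eq:induction}
\|F_n-R_{\omega_n}\|_{\delta_n}\le\epsilon_n.
\end{equation}
We start with $H_0=\id$ and $\omega_0=\omega$. Assume \eqref{eq:induction} holds for $n$, and write $F_n-R_{\omega_n}=\xi=(u,w)$. We apply Lemma~\ref{lem:cohom} to $w$ and obtain $w^*$, of norm at most $A_n\epsilon_n$ in $\sA_{\delta_n-\sigma_n}$. By \eqref{eq:lip}, the vector
$$v=u+\omega_n(y+w^*)-\omega_n(y)$$
obeys the same bound. We apply Lemma~\ref{lem:cohom} to $v$ and obtain $v^*$, of norm at most $A_n^2\epsilon_n$ in $\sA_{\delta_{n+1}}$. We put
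$$\xi^*=(v^*,w^*),\quad h=\id+\xi^*,\quad\omega_{n+1}=\omega_n+[v],\quad b=[w],\quad\chi=\id+(\omega_{n+1},b).$$
By \eqref{eq:small}, the maps $h$ and $\chi$ lie in $\sG_{\delta_{n+1}}$, and $\omega_{n+1}$ is $\gamma$-independent. We have
\begin{align*}
F_n\circ h&=\id+\xi^*+(\omega_n+v,\,w)+(\xi\circ h-\xi),\\
h\circ\chi&=\id+(\omega_n+[v],\,[w])+\xi^*\circ\chi.
\end{align*}
Since $\xi^*\circ R_{\omega_n}=\xi^*+(v-[v],w-[w])$, it follows that
$$F_n\circ h-h\circ\chi=(\xi\circ h-\xi)+(\xi^*\circ R_{\omega_n}-\xi^*\circ\chi).$$
By \eqref{eq:lip}, the two terms on the right have norms at most $\epsilon_n\cdot A_n^2\epsilon_n$ and $A_n^2\epsilon_n\cdot A_n\epsilon_n$. So, letting $H_{n+1}=H_n\circ h$, we get
\begin{equation}\label{eq:almost}
\|F_{n+1}-\chi\|_{\delta_{n+1}}=\|F\circ H_{n+1}-H_{n+1}\circ\chi\|_{\delta_{n+1}}\le\epsilon_{n+1}.
\end{equation}

It remains to bound the drift $b$, and this is where exactness is used. Let $\Psi=\Phi(H_{n+1})=\Phi(F\circ H_{n+1})$. By \eqref{eq:flux1}, \eqref{eq:flux2} and \eqref{eq:almost}, we have
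$$\|\Psi(y+b(y))-\Psi(y)\|\le\epsilon_{n+1}.$$
On the other hand, $\|\Psi-y\|\le|p|<1$ by \eqref{eq:flux1}, and so the left-hand side equals $\|b\|$. Thus $\|\chi-R_{\omega_{n+1}}\|\le\epsilon_{n+1}$, and \eqref{eq:induction} holds for $n+1$.

Finally, both $\|H_{n+1}-H_n\|_1$ and $\|\omega_{n+1}-\omega_n\|$ are at most $\kappa_n\gamma$. So $H_n$ converges to some $H\in\sG_1$, and $\omega_n$ converges to a $\gamma$-independent $\omega_\infty$. Letting $n\to\infty$ in \eqref{eq:induction} proves Proposition~\ref{pro:kam}.
\end{proof}

\subsection{The neighborhood of the periodic point}\label{subsec:chart}

We keep the notation of Definition~\ref{def:nondeg} and put $N=3s+1$. We replace $z_1,\dots,z_d$ by rational functions which agree with them to a high order at $o$. Then (ii) still holds, and $\Omega$ differs from the standard form $\Omega_0$ by $O(z^N)$.

Let $K$ be a finitely generated field over which all these data are defined. By Cassels' embedding theorem \cite{Cas}, there are an odd prime $p$ and an embedding $K\hookrightarrow\Q_p$ under which each $\lambda_i$ is a unit. We extend it to an embedding $\bar K\hookrightarrow\C_p$. Passing from $g$ to $g^{p-1}$ replaces $\lambda$ and $a$ by $\lambda^{p-1}$ and $(p-1)a$. This preserves (ii) and (iii), and we will not need (i).

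{\bf So, from now on, we assume that each $\lambda_i$ lies in $1+p\Z_p$.}

Next we make $\Omega$ standard by Moser's homotopy argument. We write $\Omega-\Omega_0=d\varpi$, where $\varpi=O(z^{N+1})$ converges near $0$. We define a vector field $Y_t$ by requiring that its contraction with $\Omega_0+t(\Omega-\Omega_0)$ equal $-\varpi$. This field is $O(z^{N+1})$, so it becomes arbitrarily small, uniformly for $|t|\le1$, after rescaling a small polydisc. Therefore its flow converges there for $|t|\le1$. The time-one map has the form $z+O(z^{N+1})$, and it pulls $\Omega$ back to $\Omega_0$.

{\bf Thus, from now on, $z$ is a system of standard analytic coordinates on a polydisc $\Delta$ around $o$, in which {\rm (ii)} and {\rm (iii)} hold.}

We choose an affine neighborhood $X_0$ of $o$ on which the iterates of $f$ up to $g$ are defined step by step and are local isomorphisms. We shrink $\Delta$ so that $\Delta\subset X_0(\C_p)$, and so that $g$ and all regular functions on $X_0$ are given by power series converging on $\Delta$. The form $g^*\beta-\beta$ is closed, and so we may also assume that it has an analytic primitive on $\Delta$.

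Let $\ell_1,\dots,\ell_d$ be distinct primes greater than $\max\{N,d\}$. For a large integer $\nu$, we put
$$\rho=|p|^\nu,\qquad z_i^0=p^{\nu}\cdot p^{1/\ell_i},\qquad I_j^0=I_j(z^0),\qquad\tau=p^{q\nu+1},$$
where $q$ is the common degree of the monomials $I_j$. Then $|\tau|<|I_j^0|<|\tau/p|$. We introduce the coordinates $(\theta,y)$ by
\begin{equation}\label{eq:chart}
z_i=z_i^0\theta_i\quad(1\le i\le r),\qquad I_j=I_j^0+\tau y_j\quad(1\le j\le d-r).
\end{equation}
These equations express each of $z_1,\dots,z_d$ as a unit of $\sA_2$, with $\|z_i\|_2=O(\rho)$ and $\|z_i^{-1}\|_2=O(\rho^{-1})$. Here and below, the implied constants do not depend on $\nu$. We denote this parametrization by $z(\theta,y)$. For large $\nu$, its image lies in $\Delta$.

\begin{lemma}\label{lem:hyp}
For all large $\nu$, the map $g$ is given in the coordinates \eqref{eq:chart} by an element $F\in\sG_2$ which satisfies the hypotheses of Proposition~\ref{pro:kam}.
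\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hyp}]
We let $\omega(y)=\log\lambda+a(I^0+\tau y)$; then $\|\omega\|\le|p|$ for large $\nu$. The normal form $z\mapsto\lambda\exp(a(I))\cdot z$ corresponds to $R_\omega$. By (ii), each coordinate of $g(z)$ equals the corresponding coordinate of the normal form multiplied by a factor $1+e_i$, where $\|e_i\|_2=O(\rho^N)$. Since $\|I_j/\tau\|_2\le|p|^{-1}$, we get
$$\|F-R_\omega\|_2=O(\rho^N)=O(\rho^{3s+1}).$$

Now we verify \eqref{eq:dioph}. We write $a=\sum_\alpha a_\alpha I^\alpha$ with $a_\alpha\in\Q_p^r$, so that
$$m\cdot\omega(y)=m\cdot\log\lambda+\sum_{\alpha\ne0}(m\cdot a_\alpha)(I^0+\tau y)^\alpha.$$
The coefficients $m\cdot\log\lambda$ and $m\cdot a_\alpha$ lie in $\Q_p$, and $|(I^0+\tau y)^\alpha|=|(I^0)^\alpha|$. By our choice of the $\ell_i$, the valuations of the monomials of degree at most $N$ in $z^0$ are pairwise distinct modulo $\Z$. Hence the nonzero terms of the above sum have distinct absolute values, and $|m\cdot\omega(y)|$ is the largest of them. By (iii), the linear map $m\mapsto(m\cdot a_\alpha)_\alpha$ is injective on $\Q_p^r$ even if we keep only those $\alpha$ for which $I^\alpha$ has degree at most $s$ in $z$. Therefore \eqref{eq:dioph} holds with $\gamma=c\rho^s$, for a constant $c>0$ independent of $\nu$. For large $\nu$ we obtain $\|F-R_\omega\|_2\le2^{-10}\gamma^3$.

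Finally, we show that $F$ is exact. For $\phi=\id+(u,w)\in\sG_1$ and a fixed $y$, consider the map $\iota_{\phi,y}\colon\theta\mapsto z(\phi(\theta,y))$. In type (V), we have $\beta=I_1\dlog z_1\wedge\dots\wedge\dlog z_r$, and so
$$\iota_{\phi,y}^*\beta=\big(I_1^0+\tau(y_1+w_1)\big)\det J\ \dlog\theta_1\wedge\dots\wedge\dlog\theta_r.$$
Here $[\det J]=1$, because $\bigwedge_i(\dlog\theta_i+du_i)-\bigwedge_i\dlog\theta_i$ is an exact form. In type (S), we have $\beta=\sum_iI_i\dlog z_i$, and so
$$\iota_{\phi,y}^*\beta=\sum_{i,j}\big(I_i^0+\tau(y_i+w_i)\big)J_{ij}\dlog\theta_j.$$
In both cases, the constant terms of the coefficients of $\iota_{\phi,y}^*\beta$ form the vector
\begin{equation}\label{eq:periods}
I^0+\tau\,\Phi(\phi)(y).
\end{equation}
Since $\iota_{F\circ\phi,y}=g\circ\iota_{\phi,y}$, the forms $\iota_{F\circ\phi,y}^*\beta$ and $\iota_{\phi,y}^*\beta$ differ by an exact form, whose constant terms vanish. So $\Phi(F\circ\phi)=\Phi(\phi)$.
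\end{proof}

We fix a large $\nu$, and we let $H$ and $\omega_\infty$ be given by Proposition~\ref{pro:kam}. We define $U$ as the set of all points $z(\theta,y)$ with $|\theta_i|=1$ and $|y_j|\le1$. It is open and invariant under $g$, so its points have well-defined orbits under $f$. Since $H$ is invertible, each $x\in U$ can be written as $\iota(\theta^0)$, where $\iota=\iota_{H,y}$ for some $y$, and $|\theta^0_i|=1$. The map $\iota$ is an analytic immersion of the polyannulus $e^{-1}\le|\theta_i|\le e$, and
\begin{equation}\label{eq:rotation}
g(\iota(\theta))=\iota(\mu\theta),\quad\text{where }\mu=\exp\omega_\infty(y).
\end{equation}
By \eqref{eq:dioph}, the numbers $\mu^m$, for $m\in\Z^r$, are pairwise distinct.

\begin{lemma}\label{lem:minimal}
A regular function on $X_0$ which vanishes on $\OO_g(x)$ vanishes on the image of $\iota$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:minimal}]
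Let $G$ be such a function, and write $G(\iota(\theta^0\theta))=\sum_mc_m\theta^m$, where $c_m\to0$. By \eqref{eq:rotation}, we have $\sum_mc_m(\mu^m)^n=0$ for all $n\ge0$. So
\begin{equation}\label{eq:moments}
\sum_mc_mQ(\mu^m)=0
\end{equation}
for each polynomial $Q$. The numbers $\mu^m$ lie in the compact set $S=\{\mu^m\colon m\in\Z_p^r\}$. By Kaplansky's theorem \cite{Kap}, polynomials are uniformly dense in the continuous functions $S\to\C_p$, and so \eqref{eq:moments} holds for all continuous $Q$. Suppose that some $c_m$ is nonzero. Only finitely many indices realize $\max_m|c_m|$. Taking for $Q$ the characteristic function of a small disc which contains $\mu^m$ for exactly one of them, we contradict \eqref{eq:moments}.
\end{proof}

By Lemma~\ref{lem:minimal}, the orbit $\OO_g(x)$ and the image of $\iota$ have the same Zariski closure. This closure is irreducible, because the analytic functions on a polyannulus form an integral domain. It has dimension at least $r$, because $\iota$ is an immersion. The proof of Theorem~\ref{thm:tori} is complete.

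\section{Proof of Theorem~\ref{thm:volume}}\label{sec:volume}

Assume that $f$ preserves no nonconstant rational function. Then the same holds for each iterate $f^n$. Indeed, if $\varphi\circ f^n=\varphi$, then the elementary symmetric functions of $\varphi,\varphi\circ f,\dots,\varphi\circ f^{n-1}$ are preserved by $f$. So they are constant, and then so is $\varphi$.

We call an irreducible hypersurface \emph{invariant} under a birational self-map if the map is a local isomorphism at its generic point and fixes that point. We use the following theorem of Cantat \cite{Can10} (see also \cite{BMT}): \emph{in characteristic $0$, a birational self-map with infinitely many invariant irreducible hypersurfaces preserves a nonconstant rational function.}

Let $K$, $g$ and $U$ be given by Theorem~\ref{thm:tori}. By Cantat's theorem, the union $Y$ of the irreducible hypersurfaces of $X_{\bar K}$ invariant under $g$ is a proper closed subset. The set $U\setminus Y(\C_p)$ is open and nonempty, and it consists of smooth points. Since $\bar K$ is algebraically closed and dense in $\C_p$, this set contains a point $x\in X(\bar K)$.

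Let $Z$ be the Zariski closure of $\OO_g(x)$. It is defined over $\bar K$, it is irreducible, and $\dim Z\ge r=d-1$. The map $g$ is a local isomorphism at $x$ and sends $\OO_g(x)$ into itself, so it induces a birational self-map of $Z$. Since $x\notin Y$, the variety $Z$ is not a hypersurface. Hence $Z=X$, which proves Theorem~\ref{thm:volume}.

\section{Proof of Theorem~\ref{thm:symplectic}}\label{sec:symplectic}

Here the invariant tori have codimension $2$, and Cantat's theorem is not enough. The additional input is that $\eta$ has nonzero periods on them.

\begin{lemma}\label{lem:surface}
Let $g$ be a birational self-map of a smooth complex projective surface $Z$. Let $\eta$ be a closed rational $1$-form on $Z$ such that $\eta\notin d\,\C(Z)$ and $g^*\eta-\eta\in d\,\C(Z)$. Then $d_1(g)=1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:surface}]
We recall two classical facts. The residue divisor of a closed rational $1$-form has trivial class in $H^2(Z,\C)$. Also, the space of closed rational $1$-forms without residues, modulo $d\,\C(Z)$, is naturally isomorphic to $H^1(Z,\C)$.

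Suppose that $d_1(g)>1$. By \cite{Can99,DF}, the map $g$ preserves no rational fibration over a curve. Moreover, after a birational change of $Z$, either $Z$ is a rational, K3 or Enriques surface, or $Z$ is an abelian surface and $g$ is an automorphism.

{\bf Case 1.} $Z$ is a rational, K3 or Enriques surface.

Then $H^1(Z,\C)=0$, and so the residue divisor of $\eta$ is nonzero. We write it as $\sum_ic_iD_i$, where the $c_i\in\C$ are linearly independent over $\Q$ and the $D_i$ are nonzero integral divisors. Each $D_i$ has trivial class in $H^2(Z,\Q)$, and so one of its multiples is principal. After rescaling the $c_i$, we get nonconstant rational functions $\varphi_i$ such that $\eta-\sum_ic_i\dlog\varphi_i\in d\,\C(Z)$. Hence $\sum_ic_i\dlog((\varphi_i\circ g)/\varphi_i)$ has no residues. By the independence of the $c_i$, each $(\varphi_i\circ g)/\varphi_i$ is constant. So $g$ preserves the fibration defined by $\varphi_1$, a contradiction.

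{\bf Case 2.} $Z$ is an abelian surface.

Since $d_1(g)>1$, the intersection form is negative definite on the real $(1,1)$-classes fixed by $g$. Effective divisors on $Z$ have nonnegative self-intersection, and so none of them is invariant, apart from $0$. The support of the residue divisor of $\eta$ is invariant, so it is empty. Therefore $\eta$ defines a nonzero class in $H^1(Z,\C)$ fixed by $g$. This is impossible, because the eigenvalues of $g$ on $H^1(Z,\C)$ have absolute value $d_1(g)^{\pm1/2}$.
\end{proof}

We also need two results on heights. Let $g$ be a dominant rational self-map of a projective variety over $\bar\Q$, and let $h\ge1$ be a Weil height attached to an ample divisor. For a point $x$ with a well-defined orbit, put $\overline\alpha_g(x)=\limsup_nh(g^n(x))^{1/n}$.
\begin{itemize}
\item If the variety is smooth, then $\overline\alpha_g(x)\le d_1(g)$ (Matsuzawa \cite{Mat}).
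\item For each $\epsilon>0$, the points $x$ with a well-defined orbit and with $\overline\alpha_g(x)>d_1(g)-\epsilon$ are dense for the adelic topology of \cite{Xie25} (Matsuzawa and Xie \cite{MX}). This set of points is stable under the Galois group of a number field $K$ of definition. So, for each embedding $\bar\Q\hookrightarrow\C_p$, it meets every nonempty $p$-adic open set.
\end{itemize}

We can now prove Theorem~\ref{thm:symplectic}. We may assume that $X$ is projective and that $f$ preserves no nonconstant rational function. We run the construction of Subsection~\ref{subsec:chart}. We have $g^*\eta-\eta=dS$ for a rational function $S$, which is regular at $o$ because $dS$ is. We choose $X_0$ so that $\eta$ and $S$ are regular on it. Since $d\eta=d\beta$, we may also choose $\Delta$ so that $\eta-\beta$ has an analytic primitive on it.

Let $Y$ be as in Section~\ref{sec:volume}. Since $d_1(g)>1$, there exists $x\in X(\bar\Q)$ which lies in $U\setminus Y(\C_p)$ and satisfies $\overline\alpha_g(x)>1$. Let $Z$ be the Zariski closure of $\OO_g(x)$, and let $\iota=\iota_{H,y}$ be the invariant torus through $x$. We know that $Z$ is irreducible, that $\dim Z\ge2$, and that $Z$ is not a hypersurface. If $Z=X$, we are done.

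{\bf So, from now on, we assume that $Z$ is a surface, and we derive a contradiction.}

First we show that $\eta|_Z$ is closed. We write $\iota^*\Omega=G(\theta)\dlog\theta_1\wedge\dlog\theta_2$. By \eqref{eq:rotation}, we have $G(\mu\theta)=G(\theta)$, and so $G$ is constant. The form $\iota^*\Omega$ is exact, and so $G=0$. The immersion $\iota$ has Zariski dense image in the surface $Z$; hence $\Omega|_Z=0$.

Next we show that $\eta|_Z$ is not the differential of a rational function. The coefficients of $\dlog\theta_1$ in $\iota^*\eta$ and in $\iota^*\beta$ have the same constant term. By \eqref{eq:periods}, it equals $I_1^0+\tau\Phi(H)_1(y)$, which is nonzero since $|\tau|<|I_1^0|$. Suppose that $\eta|_Z=d(G_1/G_2)$, where $G_1$ and $G_2$ are regular on $X_0$ and $G_2|_Z\ne0$. Then $G_2\circ\iota$ is a nonzero Laurent series. On a suitable smaller polyannulus one of its terms strictly dominates the others, and so $(G_1/G_2)\circ\iota$ is a convergent Laurent series there. Its image under $\partial_1$ has no constant term, which is a contradiction. The same argument applies after any extension of the ground field, since exactness is a linear condition on a primitive.

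Let $\pi\colon\tilde Z\to Z$ be a resolution of singularities which is an isomorphism over the smooth locus, and let $\tilde g$ be the birational self-map of $\tilde Z$ induced by $g$. By Lemma~\ref{lem:surface}, we have $d_1(\tilde g)=1$. The map $g|_Z$ is a local isomorphism along the dense set $\OO_g(x)$, and so this orbit lies in the smooth locus of $Z$. It therefore lifts to a well-defined orbit $\OO_{\tilde g}(\tilde x)$. The pullback of a height on $X$ is bounded by a constant multiple of an ample height on $\tilde Z$. Hence
$$1<\overline\alpha_g(x)\le\overline\alpha_{\tilde g}(\tilde x)\le d_1(\tilde g)=1.$$
This contradiction proves Theorem~\ref{thm:symplectic}.

\begin{rem}\label{rem:limits}
The bound $r$ in Theorem~\ref{thm:tori} is optimal. In type (V), take multiplicatively independent $\lambda_1,\dots,\lambda_r$, and consider the birational self-map of $\A^d$ which fixes $I_1$ and multiplies $z_i$ by $\lambda_i(1+I_1^i)$ for $i\le r$. In type (S), use the factors $\lambda_i(1+I_i)$ and fix each $I_j$. In both cases the origin is a non-degenerate fixed point, while each orbit lies in a fiber of $I$. So the passage from dimension $r$ to dimension $d$ requires a global argument. For a symplectic map with $d\ge6$, we do not know how to exclude orbit closures of dimension between $r+1$ and $d-2$.
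\end{rem}

\end{document}
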